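\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Lem}{Lemma}
\newtheorem{theorem}{Theorem}
\def\lev{\operatorname{lev}}
\def\skeletons{\operatorname{skeletons}}
\def\PP{\mathcal P}

\title{Approximate Distance Oracles in Linear Time for Sparser Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an undirected graph with $n$ vertices, $m$ edges, and non-negative edge weights, and let $2\le k\le\log n$ be an integer. We construct a $(2k-1)$-approximate distance oracle for $G$ of size $O(kn^{1+1/k})$ and query time $O(\log\log k)$ in $O(k^2m+n^{1+f(k)})$ expected time, where
\[
  f(k)=2^{O(\sqrt{\log k})}/k=k^{-1+o(1)}.
\]
The best earlier bounds of this form, due to Wulff-Nilsen and to Kadria and Roditty, have $f(k)=\Theta(1/\sqrt k)$. For any fixed $\epsilon>0$, we also obtain $f(k)=O(k^{-1+\epsilon})$ with a query time that is independent of $k$. Hence, for fixed $k$, preprocessing takes linear time as soon as $m\ge n^{1+k^{-1+o(1)}}$.
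\end{abstract}

\section{Introduction}\label{sec:Intro}
Many applications ask for distances between a large number of vertex pairs in one fixed graph. Searching the graph for each pair is slow, and a table of all distances is too large. An \emph{approximate distance oracle} is a compact data structure that quickly returns an estimate instead. It has \emph{stretch} $\delta$ if every estimate lies between the true distance and $\delta$ times the true distance.

For an undirected graph with $n$ vertices, $m$ edges, and non-negative weights, Thorup and Zwick~\cite{TZ} gave an oracle with stretch $2k-1$, size $O(kn^{1+1/k})$, query time $O(k)$, and preprocessing time $O(kmn^{1/k})$. Under the girth conjecture of Erd\H{o}s, the exponent in the size bound cannot be improved. Mendel and Naor~\cite{MN} obtained constant query time with stretch $O(k)$. For stretch $2k-1$, Wulff-Nilsen~\cite{WN13} lowered the query time to $O(\log k)$. Chechik lowered it to $O(1)$~\cite{C14} and then removed the factor $k$ from the size~\cite{C15}. A different line of work trades a larger query time for a smaller stretch; see~\cite{CLKR}.

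Preprocessing time is less well understood. Baswana and Kavitha~\cite{BK} achieved roughly quadratic time. Wulff-Nilsen~\cite{WN12} achieved $O(\sqrt km+kn^{1+c/\sqrt k})$ time for a constant $c$, and this bound also appears in the main theorem of~\cite{WN13}. For fixed $k$ it is linear when $m\ge n^{1+c/\sqrt k}$, and he asked whether linear time is possible for sparser graphs. Kadria and Roditty~\cite{KR} posed the problem of finding the least $f(k)$ for which $\tilde O(m+n^{1+f(k)})$ time suffices, and they improved the constant $c$ from about $2\sqrt6$ to $2\sqrt2$. To our knowledge, this is the best bound known for large $k$. The square root has the same cause in both papers. The graph is replaced by a spanner~\cite{BS}, an oracle is built for the spanner, and the two stretches multiply, so each must be about $\sqrt k$.

Superlinear lower bounds on preprocessing time were derived from the 3SUM hypothesis~\cite{ABF,JX}; they give $f(k)=\Omega(1/k)$. That hypothesis has since been refuted~\cite{AV}, so we make no claim of optimality.

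\paragraph{Our contributions:}
We show that $f(k)\le k^{-1+o(1)}$. More precisely, there is a constant $C$ such that for every integer $1\le q\le\sqrt{\log k}$, an oracle with stretch $2k-1$, size $O(kn^{1+1/k})$, and query time $O(1+\log q)$ can be built in expected time
\[
  O\bigl(k^2m+n^{1+k^{C/q}/k}\bigr).
\]
This is Theorem~\ref{Thm:Main}. Table~\ref{tab:Oracles} shows the two ends of the tradeoff. Our constants are very large, so the improvement is asymptotic in $k$, and~\cite{KR} remains better for small $k$. We keep the factor $k$ in the size that is avoided in~\cite{C15}.

We replace the spanner by $K$ graphs $\Gamma_1,\ldots,\Gamma_K$, called skeletons. As $J$ grows, $\Gamma_J$ becomes coarser, but it also becomes so small that we can afford an oracle of stretch $O(K/J)$ for it. We prove that every distance is preserved up to a factor of $JK^{o(1)}$ by some $\Gamma_J$. The two stretches still multiply, but their product is now $K^{1+o(1)}$. The main difficulty is that different parts of a shortest path may call for different values of $J$. Our algorithm handles this by repeatedly passing the distances found in each skeleton to all the others.

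Several ingredients come from earlier work. The sampling hierarchy and the pruned Dijkstra searches are those of~\cite{TZ}. Nearby pairs are handled by a sparse subgraph from~\cite{BK}, as in~\cite{WN12,KR}. Using a smaller stretch parameter on a smaller sample is an idea from~\cite{RTZ,WN12,KR}. Alternating cluster growth with contraction has been used for spanners~\cite{BP,BDGMN}, with a loss of $k^{o(1)}$ in~\cite{BDGMN}, and the proof of Lemma~\ref{Lem:Short} follows that pattern. We cut paths into pieces as in the analysis of emulators~\cite{TZ06}. Searching for a large gap between pivot distances, and doing so by binary search, comes from~\cite{WN13}.

\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Query time & Space & Preprocessing time & Reference\\
\hline
$O(k)$ & $O(kn^{1+1/k})$ & $O(kmn^{1/k})$ & \cite{TZ}\\
\hline
$O(\log k)$ & $O(kn^{1+1/k})$ & $O(\min\{kmn^{1/k},\sqrt km+kn^{1+c/\sqrt k}\})$ & \cite{WN12,WN13}\\
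\hline
$O(1)$ & $O(kn^{1+1/k})$ & $\tilde O(mn^{1/k})$ & \cite{C14}\\
\hline
$O(k\log\log n)$ & $O(n^{1+1/k})$ & $\tilde O(m+n^{1+2\sqrt2/\sqrt k})$ & \cite{KR}\\
\hline
$O(1)$ & $O(kn^{1+1/k})$ & $O(k^2m+n^{1+O(k^{-1+\epsilon})})$ & This paper\\
\hline
$O(\log\log k)$ & $O(kn^{1+1/k})$ & $O(k^2m+n^{1+2^{O(\sqrt{\log k})}/k})$ & This paper\\
\hline
\end{tabular}
\caption{Preprocessing bounds for stretch $2k-1$. Here $\epsilon>0$ is any constant.}\label{tab:Oracles}
\end{table}

\paragraph{Organization of the paper:}
Section~\ref{sec:Prelim} fixes notation. Section~\ref{sec:Skeletons} constructs the skeletons, and Section~\ref{sec:Stretch} analyzes how well they preserve distances. Section~\ref{sec:Oracle} turns them into an oracle, and Section~\ref{sec:Concl} lists open problems.

\section{Preliminaries}\label{sec:Prelim}
The input $G=(V,E)$ is a connected simple undirected graph. We first contract all edges of weight zero and keep $n$ as an upper bound on the number of vertices. Distinct vertices then have positive distance. We write $d$ for distances in $G$ and $d_H$ for distances in another graph $H$. Logarithms are to base $2$, and $\tilde O$ hides factors polylogarithmic in $n$. We assume $2\le k\le\log n$, since a larger $k$ does not improve the size bound.

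We use the following result as a black box. For a disconnected graph it is applied to each component, and the answer is $\infty$ for vertices in different components.
\begin{Lem}[Chechik~\cite{C14}]\label{Lem:Chechik}
Let $H$ be an undirected graph with non-negative weights, $n'\le n$ vertices, and $m'$ edges, and let $2\le t\le\log n$ be an integer. An oracle for $H$ with stretch $2t-1$, size $O(t(n')^{1+1/t})$, and query time $O(1)$ can be built in $\tilde O((m'+n')(n')^{1/t})$ expected time.
\end{Lem}

Fix an integer $2\le K\le\log n$. We sample a Thorup--Zwick hierarchy, indexed from $1$. Let $A_1=V$. For $1\le j<K$, the set $A_{j+1}$ contains each vertex of $A_j$ independently with probability $n^{-1/K}$, except that one fixed vertex is always kept. Let $A_j=\emptyset$ for $j>K$.

For a vertex $x$, let $\lev(x)$ be the largest $j$ with $x\in A_j$. For $j\le K$, let $p_j(x)$ be a vertex of $A_j$ nearest to $x$ and let $h_j(x)=d(x,p_j(x))$. Set $h_j(x)=\infty$ for $j>K$. All these values are found by $K$ runs of Dijkstra's algorithm in $O(K(m+n\log n))$ time. For real $r\ge0$, define
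\[
  g_x(r)=\max\{j\mid h_j(x)\le r\}\in\{1,\ldots,K\}.
\]
This non-decreasing function measures the size of the ball of radius $r$ around $x$ on a logarithmic scale. The triangle inequality gives
\begin{equation}\label{eq:Lip}
  h_j(y)\le h_j(x)+d(x,y)\qquad\text{and}\qquad g_y(r)\le g_x(r+d(x,y)).
\end{equation}

For $1\le J\le K$, the \emph{$J$-bunch} of a vertex $a$ is
\[
  B_J(a)=\{b\in A_J\mid g_a(d(a,b))\le\lev(b)+J/4\}.
\]
The $1$-bunch is the usual bunch of~\cite{TZ}.
\begin{Lem}\label{Lem:Sizes}
With high probability, $|A_J|=O(n^{1-(J-1)/K}+\log n)$ and $|B_J(a)|=\tilde O(n^{(J/4+1)/K})$ for all $J\le K$ and all $a\in V$.
\end{Lem}
\begin{proof}
The first bound is a Chernoff bound. For the second, fix $j\le K$ and let $j'=j+\lfloor J/4\rfloor+1$. The vertices of level $j$ in $B_J(a)$ lie in $A_j$ and are strictly closer to $a$ than $A_{j'}$ is. If $j'>K$, the first bound shows that $A_j$ itself is small enough. If $j'\le K$, then given $A_j$, each of its vertices lies in $A_{j'}$ independently with probability at least $n^{-(J/4+1)/K}$. With high probability, $A_{j'}$ therefore contains one of the $O(n^{(J/4+1)/K}\log n)$ vertices of $A_j$ nearest to $a$. Now sum over $j$.
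\end{proof}
From now on we assume that these bounds hold. They affect only time and space, so we can restart the construction whenever it exceeds its time or space bound.

\section{Constructing the Skeletons}\label{sec:Skeletons}
A \emph{record} is an undirected edge $(a,b,\omega)$ between two vertices of $G$, possibly equal, with a finite weight $\omega\ge d(a,b)$. An ordered triple $(a,b,\omega)$ with $\omega<\infty$ is \emph{$J$-light} if
\[
  a,b\in A_J\qquad\text{and}\qquad g_a(\omega)\le\lev(b)+J/4.
\]
This takes constant time to test, since the inequality says that $\omega<h_{\lev(b)+\lfloor J/4\rfloor+1}(a)$.

Algorithm $\skeletons$ in Figure~\ref{fig:Skeletons} maintains a set $R$ of records and, for each $J\le K$, a weighted undirected graph $\Gamma_J$ with vertex set $A_J$. Each round first moves the records into the skeletons and then creates new records from distances in the skeletons. We discard loops in $\Gamma_J$ and keep only the lightest of parallel edges. By the triangle inequality, no record and no skeleton edge weighs less than the distance in $G$ between its endpoints. Note that line~1 creates the record $(x,x,0)$ for every $x$.

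\begin{figure}[t]
\begin{tabbing}
\qquad\=\qquad\=\quad\=\quad\=\quad\=\kill
\>\texttt{Algorithm} $\skeletons(G,K)$\\[6pt]
\>1.\>$R\leftarrow$ the edges of $G$ and all triples $(x,p_j(x),h_j(x))$ with $x\in V$, $j\le K$\\
\>2.\>$\Gamma_J\leftarrow(A_J,\emptyset)$ for $J=1,\ldots,K$\\
\>3.\>repeat for $2\lceil\log K\rceil+2$ rounds\\
\>4.\>\>for each $(a,b,\omega)\in R$, in both orientations, and all $1\le J\le j\le K$\\
\>5.\>\>\>if $(p_J(a),\,p_j(b),\,h_J(a)+\omega+h_j(b))$ is $J$-light, add it as an edge to $\Gamma_J$\\
\>6.\>\>for $J=1,\ldots,K$, add to $R$ every $J$-light triple $(a,b,d_{\Gamma_J}(a,b))$
\end{tabbing}
\caption{Building the skeletons. We say that the triple in line 5 is \emph{proposed} by the record.}\label{fig:Skeletons}
\end{figure}

\begin{Lem}\label{Lem:Time}
Each $\Gamma_J$ has $\tilde O(n^{1+(2-3J/4)/K})$ edges, and $\skeletons(G,K)$ can be implemented to run in $O(K^2m)+\tilde O(n^{1+3/K})$ expected time.
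\end{Lem}
\begin{proof}
If $(a,b,\omega)$ is $J$-light and $\omega\ge d(a,b)$, then $b\in B_J(a)$. So both the number of edges of $\Gamma_J$ and the number of records created from $\Gamma_J$ in one round are at most $\sum_{a\in A_J}|B_J(a)|=\tilde O(n^{1+(2-3J/4)/K})$.

The test in line 5 has the same outcome in every round, so each record needs to be processed only once. With hashing, this takes $O(K^2)$ time for each of the $m+\tilde O(n^{1+2/K})$ records.

For line 6, suppose that $(a,b,d_{\Gamma_J}(a,b))$ is $J$-light and that $a'$ lies on a shortest path from $a$ to $b$ in $\Gamma_J$. By~\eqref{eq:Lip},
\[
  g_{a'}(d_{\Gamma_J}(a',b))\le g_a(d(a,a')+d_{\Gamma_J}(a',b))\le g_a(d_{\Gamma_J}(a,b)),
\]
so $(a',b,d_{\Gamma_J}(a',b))$ is $J$-light too. Hence we find all required triples by running Dijkstra's algorithm in $\Gamma_J$ from each $b\in A_J$, giving a vertex $a$ a tentative distance $\omega$ only if $(a,b,\omega)$ is $J$-light. A vertex $a$ is scanned in at most $|B_J(a)|$ of these searches. The time per round for $\Gamma_J$ is therefore $\tilde O(n^{1+(2-3J/4)/K}\cdot n^{(J/4+1)/K})\le\tilde O(n^{1+3/K})$.
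\end{proof}

\section{Distances in the Skeletons}\label{sec:Stretch}
The estimate that $\Gamma_J$ gives for a pair of vertices $x,y\in V$ is
\[
  D_J(x,y)=h_J(x)+d_{\Gamma_J}(p_J(x),p_J(y))+h_J(y).
\]
It is at least $d(x,y)$ and satisfies the triangle inequality. A pair $(x,y)$ is \emph{$c$-linked} if there is a walk from $x$ to $y$ that consists of one, two, or three records and has total weight at most $c$. Estimates never increase and linked pairs stay linked as the algorithm proceeds. We study the following property.
\begin{quote}
$\PP(J,\rho)$: whenever $c\ge\rho\, d(x,y)$ and $g_x(c)\le J$, the pair $(x,y)$ is $c$-linked.
\end{quote}
Our goal is $\PP(J,\rho)$ with $\rho$ only slightly larger than $J$. Section~\ref{subsec:Gaps} shows how links give skeleton paths and how skeleton paths give links. Sections~\ref{subsec:Short} and~\ref{subsec:Long} contain the two cases of an induction step, and Section~\ref{subsec:Induction} completes the induction.

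\subsection{Gaps}\label{subsec:Gaps}
A pair of numbers $(c,r)$ is a \emph{$J$-gap} of a vertex $x$ if
\[
  h_J(x)\le c\le r\qquad\text{and}\qquad g_x(r+12c)\le g_x(r)+J/4.
\]
\begin{Lem}\label{Lem:Gap}
Suppose that $c>0$, $h_J(x)\le c$, $g_x(2r)-g_x(r)\le\Delta$, and $r\ge96c\max\{1,\Delta/J\}$. Then $x$ has a $J$-gap $(c,r')$ with $r'\le2r$.
\end{Lem}
\begin{proof}
The interval $[r,2r]$ contains $\lfloor r/(12c)\rfloor\ge r/(24c)\ge4\max\{1,\Delta/J\}$ consecutive intervals of length $12c$. On one of them, $g_x$ increases by at most $J/4$.
\end{proof}

\begin{Lem}\label{Lem:Project}
Let $(c,r)$ be a $J$-gap of $z$ and let $d(z,x)\le c$. If $(x,y)$ is $c$-linked after round $t$, then $D_J(x,y)\le60r$ after round $t+1$.
\end{Lem}
\begin{proof}
Let $j=g_z(r)$, so that $J\le j\le K$. Let $(a,b,\omega)$ be one of the records on the walk from $x$ to $y$. Then $\omega\le c$, and $a$ and $b$ are within distance $2c$ of $z$. By~\eqref{eq:Lip}, $h_J(a),h_J(b)\le3c$ and $h_j(b)\le r+2c$. The edge from $p_J(a)$ to $p_j(b)$ proposed by this record thus has weight at most $r+6c$, and $d(z,p_J(a))\le5c$. Since
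\[
  g_{p_J(a)}(r+6c)\le g_z(r+11c)\le j+J/4\le\lev(p_j(b))+J/4,
\]
the edge is added to $\Gamma_J$. The same argument for the record $(b,b,0)$ gives an edge from $p_J(b)$ to $p_j(b)$ of weight at most $r+6c$. Hence $D_J(a,b)\le3c+2(r+6c)+3c\le20r$. Now sum over the walk.
\end{proof}
An edge of $G$ is a record, so the lemma applies in particular when $(x,y)$ is an edge of weight at most $c$.

\begin{Lem}\label{Lem:Merge}
Suppose that $c>0$ and that $D_J(x,y)\le c$ after round $t\ge1$. If $g_x(2r)-g_x(r)\le\Delta$ and $r\ge96c\max\{1,\Delta/J\}$, then $(x,y)$ is $5r$-linked after round $t$.
\end{Lem}
\begin{proof}
Each of $h_J(x)$, $h_J(y)$, and $d(x,y)$ is at most $c$. By Lemma~\ref{Lem:Gap}, $x$ has a $J$-gap $(c,r')$ with $r'\le2r$. Let $j=g_x(r')\ge J$, $a=p_J(x)$, and $b=p_j(y)$. Then $h_j(y)\le r'+c$.

The record $(y,y,0)$ proposes an edge from $p_J(y)$ to $b$ of weight at most $r'+2c$. This edge is added in round $1$ because $g_{p_J(y)}(r'+2c)\le g_x(r'+4c)\le j+J/4$. So $\omega=d_{\Gamma_J}(a,b)\le r'+3c$ in round $t$. As $g_a(\omega)\le g_x(r'+4c)\le j+J/4$, line~6 creates the record $(a,b,\omega)$. The walk $x,a,b,y$ has weight at most $c+(r'+3c)+(r'+c)\le5r$.
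\end{proof}

\subsection{Short pairs}\label{subsec:Short}
We fix the absolute constants
\[
  \alpha=2^{20},\qquad \beta_0=65^{\alpha^2},\qquad \beta=\alpha^{\alpha^2}\ge600\beta_0.
\]
The following assumption is in force for Lemmas~\ref{Lem:Short}, \ref{Lem:Long}, and~\ref{Lem:Step}.
\begin{quote}
$J_0$ and $N$ are positive integers, $\rho\ge\beta^{N+1}$, and $\PP(J_0,\rho)$ holds after round $t$.
\end{quote}
We put $\sigma=\alpha^{\lceil\sqrt N\rceil}$ and aim to raise the level from $J_0$ to $\alpha^NJ_0$. Note that
\begin{equation}\label{eq:sigma}
  \text{if $i\ge0$ and $\sigma^i\le\alpha^N$, then $i\le\sqrt N$ and so }2^{18}\cdot192^{i+1}\le\sigma^2.
\end{equation}

Given a shortest path $P$ from $x$ to $y$ and a length $\ell_z\ge0$ for each $z\in P$, we cut $P$ into \emph{pieces} as follows. Start at $z=x$ and let $z'$ be the last vertex of $P$ with $d(z,z')\le\ell_z$. If $z'=y$, the subpath from $z$ to $z'$ is the final piece. Otherwise, let $z''$ be the successor of $z'$. The subpath from $z$ to $z''$ is then a piece, and we continue from $z''$. Every piece but the final one is longer than $\ell_z$.

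The first case is that of a path so short that all its vertices can use the same gap.
\begin{Lem}\label{Lem:Short}
Let $d(x,y)\le\ell$ and $g_x(2\ell)\le J_0$. Let $J_0\le L\le\alpha^NJ_0$, $c\ge\sigma^3\rho\ell L/J_0$, and $g_x(c)\le L$. Then $(x,y)$ is $c$-linked after round $t+1$.
\end{Lem}
\begin{proof}
Let $h=h_{J_0+1}(x)$. If $h>\rho\ell$, then $(x,y)$ is $\rho\ell$-linked by $\PP(J_0,\rho)$. So assume $2\ell<h\le\rho\ell$.

Put $J_i=\sigma^iJ_0$ and $c_i=(192\sigma)^ih$. We have $h_{J_0}(x)\le c_0$. Let $i\ge0$ be the least index with $h_{J_{i+1}}(x)>c_{i+1}$. Then $h_{J_{i'}}(x)\le c_{i'}$ for all $i'\le i$. We claim that $J_i\le L$. If not, there is an $i'<i$ with $J_{i'}\le L<J_{i'+1}$. Then $\sigma^{i'}\le L/J_0\le\alpha^N$, and~\eqref{eq:sigma} gives
\[
  c_{i'+1}=192^{i'+1}\sigma\cdot\sigma^{i'}h\le\sigma^3(L/J_0)\rho\ell\le c.
\]
This implies $g_x(c)\ge J_{i'+1}>L$, a contradiction.

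Since $g_x(c_{i+1})<\sigma J_i$, Lemma~\ref{Lem:Gap} applies with $r=c_{i+1}/2=96\sigma c_i$ and $\Delta=\sigma J_i$. It gives a $J_i$-gap $(c_i,r')$ of $x$ with $r'\le c_{i+1}$.

Cut a shortest path $P$ from $x$ to $y$ into pieces with $\ell_z=h/(2\rho)$ for all $z$. There are at most $2\rho\ell/h+1\le3\rho\ell/h$ pieces. Every $z\in P$ has $g_z(h/2)\le g_x(h/2+\ell)\le J_0$, so in each piece, $(z,z')$ is $(h/2)$-linked after round $t$. The edge $(z',z'')$, if present, has weight at most $\ell\le c_i$. All of $P$ is within distance $c_i$ of $x$, so we may apply Lemma~\ref{Lem:Project} with the gap of $x$ at most twice per piece. After round $t+1$,
\[
  D_{J_i}(x,y)\le\frac{3\rho\ell}h\cdot120c_{i+1}=360(192\sigma)^{i+1}\rho\ell=:c'.
\]
Finally, apply Lemma~\ref{Lem:Merge} with $r=c/5$ and $\Delta=L\ge J_i$. Its condition holds since, by~\eqref{eq:sigma},
\[
  5\cdot96c'L/J_i\le2^{18}\cdot192^{i+1}\sigma\rho\ell L/J_0\le c.\qedhere
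\]
\end{proof}

\subsection{Long pairs}\label{subsec:Long}
On a longer path, the functions $g_z$ can differ widely. However, a long path must come with a range of radii on which $g_x$ grows slowly. This lets us recurse on a level that is smaller by a factor of $\alpha$, and that factor pays for the constants lost in Lemmas~\ref{Lem:Project} and~\ref{Lem:Merge}. As a result, the coefficient $\kappa$ below does not depend on the depth of the recursion. Define
\[
  \kappa=1200\sigma^3\rho/J_0\qquad\text{and}\qquad M=2\beta^N.
\]
\begin{Lem}\label{Lem:Long}
Let $1\le\nu\le N$ be an integer, let $\ell>0$, and suppose that $d(x,y)\le\ell$, $g_x(2\ell)>J_0$, and $g_x(M\ell)\le\alpha^\nu J_0$. Then there is an integer $L$ with $J_0<L\le g_x(M\ell)$ such that for $J=\lceil L/\alpha\rceil$,
\[
  D_J(x,y)\le2\kappa L\ell\qquad\text{after round }t+\nu+1.
\]
\end{Lem}
\begin{proof}
We use induction on $\nu$; the argument covers $\nu=1$ as well.

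\emph{Choice of $L$.} The values $g_x(2\ell\beta^i)$ for $i=0,\ldots,N$ lie in $(J_0,\alpha^NJ_0]$. So for some $i<N$, the radius $r=2\ell\beta^i$ satisfies $g_x(\beta r)\le\alpha g_x(r)$. Let $L=g_x(\beta r)$ and $J=\lceil L/\alpha\rceil$. Then $J\le g_x(r)$, that is, $h_J(x)\le r$. We also have $\kappa L\ge\rho\ge\beta^{N+1}$.

Let $P$ be a shortest path from $x$ to $y$ and let $z\in P$. By~\eqref{eq:Lip}, $h_J(z)\le2r$ and $g_z(2\beta_0r)\le g_x(\beta r)=L$. For $0\le s\le2r$, the radii $s,65s,\ldots,65^{\alpha^2}s$ are all at most $2\beta_0r$. Hence one of them, call it $\phi_z(s)$, satisfies
\begin{equation}\label{eq:flat}
  s\le\phi_z(s)\le\beta_0s\qquad\text{and}\qquad g_z(65\phi_z(s))\le g_z(\phi_z(s))+L/\alpha^2.
\end{equation}
Note that $L/\alpha^2\le J/4$. Define
\[
  r_z=\phi_z(h_J(z))\le2\beta_0r\qquad\text{and}\qquad
  \ell_z=\frac{1200r_z}{\kappa L}=\frac{r_zJ_0}{\sigma^3\rho L}\le\frac{r_z}\rho.
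\]

\emph{Claim: if $z\in P$ and $d(z,z')\le\ell_z$, then $(z,z')$ is $5r_z$-linked after round $t+\nu$.}

If $r_z=0$, then $z'=z$ and the claim is trivial. If $g_z(2\ell_z)\le J_0$, it follows from Lemma~\ref{Lem:Short} with $c=r_z$, because $g_z(r_z)\le L$. So assume that $r_z>0$ and $g_z(2\ell_z)>J_0$. We have
\[
  M\ell_z\le Mr_z/\rho\le2r_z/\beta<r_z/\beta_0\le h_J(z),
\]
and therefore
\[
  J_0<g_z(M\ell_z)\le J-1<L/\alpha\le\alpha^{\nu-1}J_0.
\]
In particular, this case does not arise for $\nu=1$. For $\nu\ge2$, the induction hypothesis applies to $z$, $z'$, and $\ell_z$. It gives a positive integer $L'<L/\alpha$ such that for $J'=\lceil L'/\alpha\rceil$, after round $t+\nu$,
\[
  D_{J'}(z,z')\le2\kappa L'\ell_z=2400r_zL'/L=:c.
\]
Let $\Delta=L/\alpha^2$. By~\eqref{eq:flat}, $g_z(2r_z)-g_z(r_z)\le\Delta$. Both $c$ and $c\Delta/J'$ are at most $2400r_z/\alpha\le r_z/96$. Lemma~\ref{Lem:Merge} with radius $r_z$ now proves the claim.

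\emph{Summing over $P$.} Cut $P$ into pieces with the lengths $\ell_z$, and consider a piece that starts at $z$. All bounds below refer to round $t+\nu+1$. By~\eqref{eq:flat}, $(5r_z,5r_z)$ is a $J$-gap of $z$. The claim and Lemma~\ref{Lem:Project} give $D_J(z,z')\le300r_z$.

Suppose that the piece is not final, and let $\omega\le r$ be the weight of the edge $(z',z'')$. Recall that $d(z,z')\le\ell_z\le r_z$. If $\omega\le5r_z$, the same gap gives $D_J(z',z'')\le300r_z$. If $\omega>5r_z$, then $(\phi_z(\omega),\phi_z(\omega))$ is a $J$-gap of $z$, and Lemma~\ref{Lem:Project} gives $D_J(z',z'')\le60\beta_0\omega$. In both cases,
\[
  D_J(z,z'')\le600r_z+60\beta_0\omega\le\tfrac12\kappa L\ell_z+\tfrac12\kappa L\omega\le\kappa L\,d(z,z'').
\]
These pieces contribute at most $\kappa L\ell$ in total. The final piece contributes at most
\[
  300r_z\le600\beta_0r\le\beta r\le M\ell\le\kappa L\ell.\qedhere
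\]
\end{proof}

\subsection{Completing the induction}\label{subsec:Induction}
\begin{Lem}\label{Lem:Step}
$\PP(\alpha^NJ_0,\sigma^6\alpha^N\rho)$ holds after round $t+N+1$.
\end{Lem}
\begin{proof}
Let $c\ge\sigma^6\alpha^N\rho\,d(x,y)$ and $g_x(c)\le\alpha^NJ_0$. We may assume $c>0$. Put $\ell=c/(\sigma^6\alpha^N\rho)$. If $g_x(2\ell)\le J_0$, apply Lemma~\ref{Lem:Short} with $L=\alpha^NJ_0$.

Otherwise, since $M\ell\le c$, Lemma~\ref{Lem:Long} with $\nu=N$ gives $D_J(x,y)\le2\kappa L\ell$ for some $L\le\alpha^NJ_0$ and $J=\lceil L/\alpha\rceil$. Apply Lemma~\ref{Lem:Merge} with $r=c/5$ and $\Delta=\alpha^NJ_0\ge J$. Its condition holds because
\[
  5\cdot96\cdot2\kappa L\ell\cdot\Delta/J\le960\cdot1200\,\alpha\,\sigma^3\alpha^N\rho\ell\le\sigma^6\alpha^N\rho\ell=c.\qedhere
\]
\end{proof}

The factor $\sigma^6$ lost in one step is $2^{O(\sqrt N)}$, and we can take $N$ proportional to $\log J_0$. This leads to our first theorem.
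\begin{theorem}\label{Thm:Links}
There is an absolute constant $C_0$ such that for $\lambda\ge2^{C_0\sqrt{\log K}}$ and every integer $J\ge1$, property $\PP(J,\lambda J)$ holds before the last round of $\skeletons(G,K)$.
\end{theorem}
\begin{proof}
First we show that $\PP(1,1)$ holds after round $1$. Suppose that $g_x(d(x,y))=1$. Let $(a,b,\omega)$ be an edge on a shortest path from $x$ to $y$, oriented towards $y$. For $J=j=1$ this edge proposes itself, and $g_a(\omega)\le g_x(d(x,a)+\omega)=1$. So the whole path enters $\Gamma_1$, and line~6 creates the record $(x,y,d(x,y))$.

Since $g_x$ never exceeds $K$, it suffices to treat $J\le K$. Let $e=\lceil\log_\alpha J\rceil$. We construct integers $0=e_0<e_1<\cdots$, ending at $e$, and numbers $\rho_i\ge\beta^2\alpha^{e_i}$ such that $\PP(\alpha^{e_i},\rho_i)$ holds. Start with $\rho_0=\beta^2$. While $e_i<e$, let
\[
  N_i=\min\{1+\lfloor e_i/\alpha^2\rfloor,\ e-e_i\}.
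\]
Then $\beta^{N_i+1}\le\beta^2\alpha^{e_i}\le\rho_i$. By Lemma~\ref{Lem:Step}, we may take $e_{i+1}=e_i+N_i$ and $\rho_{i+1}=\alpha^{N_i+6\lceil\sqrt{N_i}\rceil}\rho_i$.

In every step but the last, $e_{i+1}+1\ge(1+\alpha^{-2})(e_i+1)$. Also, $N_i\le e_i+1\le e$. Summing a geometric series gives $\sum_i\lceil\sqrt{N_i}\rceil=O(\sqrt e)$. The final value of $\rho_i$ is thus $\beta^2\alpha^{e+O(\sqrt e)}\le2^{O(\sqrt{\log K})}J$. The number of rounds used is $1+\sum_i(N_i+1)\le1+2e\le1+2\lceil\log K\rceil$.
\end{proof}

\section{Oracle with Stretch $2k-1$}\label{sec:Oracle}
Fix an integer $q$ with $1\le q\le\sqrt{\log k}$, and let
\[
  \lambda=2^{C_0\sqrt{\log k}},\qquad\tau=\lceil k^{1/q}\rceil,\qquad Z=300\lambda\tau^2192^q,\qquad K=\lfloor k/Z\rfloor.
\]
We assume that $k\ge2Z$, so that $K\ge2$. Smaller $k$ is treated in the proof of Theorem~\ref{Thm:Main}. For $0\le i\le q$ and $u\in V$, define
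\[
  I_i=2\tau^i,\qquad\mu_i=2\lambda\tau(192\tau)^i,\qquad\theta_i(u)=h_{I_i}(u)/\mu_i.
\]
Since $I_0\le K<I_q$, the value $\theta_0(u)$ is finite and $\theta_q(u)=\infty$.

\subsection{Preprocessing}\label{subsec:Preproc}
We run $\skeletons(G,K)$ and store three things.

First, let $G_0$ be the subgraph of $G$ formed by the edges $(a,b)$ of weight less than $\max\{h_2(a),h_2(b)\}$. We store the oracle of Lemma~\ref{Lem:Chechik} for $G_0$ with parameter $k$.

Second, for each $i$ with $I_i\le K$, we store the oracle of Lemma~\ref{Lem:Chechik} for $\Gamma_{I_i}$ with parameter $\lceil2K/I_i\rceil$, together with $p_{I_i}(u)$ and $h_{I_i}(u)$ for all $u$. Its stretch is at most $5K/I_i$. Thus in constant time we can compute an estimate $E_i(u,v)$ with
\begin{equation}\label{eq:E}
  d(u,v)\le E_i(u,v)\le(5K/I_i)\,D_{I_i}(u,v).
\end{equation}

Third, for each vertex $u$, we store the indices $i_1<\cdots<i_s$ of those $i<q$ for which $\theta_{i+1}(u)>\max_{i'\le i}\theta_{i'}(u)$. We also store $T_0=\theta_0(u)$ and $T_a=\theta_{i_a+1}(u)$ for $1\le a\le s$. Then
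\[
  T_0<T_1<\cdots<T_s=\infty\qquad\text{and}\qquad\theta_{i_a}(u)\le T_{a-1}.
\]
In particular $\theta_{i_a}(u)$ is finite, so $I_{i_a}\le K$ and $E_{i_a}$ is defined.

\subsection{Query}\label{subsec:Query}
Let $u\ne v$ be the query vertices, and consider the list stored for $u$. A position $a\ge1$ \emph{succeeds} if $E_{i_a}(u,v)\le kT_a$ and \emph{fails} otherwise. Position $s$ always succeeds, and we declare that position $0$ fails. We do a binary search that maintains a failing left end and a succeeding right end. In $O(1+\log q)$ time, it finds a position $a$ that succeeds while $a-1$ fails. We return the smaller of $E_{i_a}(u,v)$ and the answer of the oracle for $G_0$.

\begin{Lem}\label{Lem:Scale}
If $0<d(u,v)\le\ell$ and $\theta_i(u)\le\ell<\theta_{i+1}(u)$, then $E_i(u,v)\le k\ell$.
\end{Lem}
\begin{proof}
Let $c=\mu_i\ell$. The hypothesis says that $h_{I_i}(u)\le c$ and $g_u(\mu_{i+1}\ell)<I_{i+1}$. As $\mu_i\ge\lambda I_{i+1}$, Theorem~\ref{Thm:Links} shows that $(u,v)$ is $c$-linked before the last round. Apply Lemma~\ref{Lem:Gap} with $r=\mu_{i+1}\ell/2=96\tau c$ and $\Delta=\tau I_i$. It gives an $I_i$-gap $(c,r')$ of $u$ with $r'\le\mu_{i+1}\ell$. By Lemma~\ref{Lem:Project}, $D_{I_i}(u,v)\le60\mu_{i+1}\ell$ after the last round. Now~\eqref{eq:E} gives
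\[
  E_i(u,v)\le300K\mu_{i+1}\ell/I_i=300K\lambda\tau^2192^{i+1}\ell\le KZ\ell\le k\ell.\qedhere
\]
\end{proof}

\begin{Lem}\label{Lem:Correct}
The query returns a value between $d(u,v)$ and $(2k-1)d(u,v)$.
\end{Lem}
\begin{proof}
Write $d=d(u,v)$. Neither candidate is smaller than $d$. If $G_0$ contains a shortest path from $u$ to $v$, its oracle returns at most $(2k-1)d$. Otherwise, some edge $(x,y)$ of a shortest path, oriented towards $v$, has weight $\omega\ge h_2(x)$. Then $h_2(u)\le d(u,x)+\omega\le d$, and so $T_0\le d$.

For any position $b\ge1$, Lemma~\ref{Lem:Scale} with $\ell=\max\{d,T_{b-1}\}$ shows that
\begin{equation}\label{eq:pos}
  d<T_b\quad\text{implies}\quad E_{i_b}(u,v)\le k\max\{d,T_{b-1}\}.
\end{equation}
So $d\ge T_b$ for every failing position $b\ge1$, and we have seen that the same holds for $b=0$. The position $a$ found by the search thus has $d\ge T_{a-1}$. If $d<T_a$, then~\eqref{eq:pos} gives $E_{i_a}(u,v)\le kd$. If $d\ge T_a$, then $E_{i_a}(u,v)\le kT_a\le kd$ because $a$ succeeds.
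\end{proof}

\subsection{Running time and space}\label{subsec:TimeSpace}
\paragraph{Preprocessing:}
The skeletons take $O(K^2m)+\tilde O(n^{1+3/K})$ time by Lemma~\ref{Lem:Time}. For each edge $(a,b)$ of $G_0$, either $b\in B_1(a)$ or $a\in B_1(b)$. So $G_0$ has $\tilde O(n^{1+5/(4K)})$ edges, and its oracle takes $\tilde O(n^{1+5/(4K)+1/k})$ time. The oracle for $\Gamma_J$ with $J=I_i$ takes $\tilde O(n^{1+(2-3J/4)/K}\cdot n^{J/(2K)})$ time. The total is $O(K^2m)+\tilde O(n^{1+3/K})$.

\paragraph{Space:}
The oracle for $G_0$ has size $O(kn^{1+1/k})$. For $2\le J\le K$, Lemma~\ref{Lem:Sizes} gives
\[
  |A_J|\,n^{J/(2K)}=O(n^{1+(1-J/2)/K}+\sqrt n\log n)=O(n).
\]
The oracle for $\Gamma_{I_i}$ therefore has size $O(Kn/I_i)$, and these sizes sum to $O(Kn)$. The values stored at the vertices take $O(qn)$ space. The records are discarded after preprocessing.

\begin{theorem}\label{Thm:Main}
There is an absolute constant $C$ with the following property. For all integers $2\le k\le\log n$ and $1\le q\le\sqrt{\log k}$, a $(2k-1)$-approximate distance oracle for $G$ with size $O(kn^{1+1/k})$ and query time $O(1+\log q)$ can be built in expected time
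\[
  O\bigl(k^2m+n^{1+k^{C/q}/k}\bigr).
\]
In particular, $q=\lfloor\sqrt{\log k}\rfloor$ gives query time $O(\log\log k)$ and preprocessing time $O(k^2m+n^{1+2^{O(\sqrt{\log k})}/k})$.
\end{theorem}
\begin{proof}
If $k\ge2Z$, we use the oracle above. As $K\ge k/(2Z)$, it is built in $O(k^2m)+\tilde O(n^{1+6Z/k})$ time. If $k<2Z$, we apply Lemma~\ref{Lem:Chechik} to $G$ itself. This takes $\tilde O(n^{5/2})$ time, which is within the same bound since $6Z/k>3$.

Because $k^{1/q}\ge2^{\sqrt{\log k}}\ge2^q$, we have $6Z\le k^{O(1/q)}$. It remains to absorb the logarithmic factors. By considering $k\le\sqrt{\log n}$ and $\sqrt{\log n}<k\le\log n$ separately, we see that
\[
  \frac{k^{1/q}}k\log n\ge\min\bigl\{\sqrt{\log n},\,2^{\sqrt{(\log\log n)/2}}\bigr\}=\omega(\log\log n).
\]
So $n^{k^{1/q}/k}$ dominates every fixed power of $\log n$, and increasing $C$ by one is enough.
\end{proof}
For fixed $\epsilon>0$ and all sufficiently large $k$, the choice $q=\lceil C/\epsilon\rceil$ gives the entry with constant query time in Table~\ref{tab:Oracles}.

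\section{Concluding Remarks}\label{sec:Concl}
For fixed $k$, we have lowered the density at which a $(2k-1)$-approximate distance oracle can be built in linear time from $n^{1+\Theta(1/\sqrt k)}$ edges to $n^{1+k^{-1+o(1)}}$ edges.

Is $\tilde O(m+n^{1+O(1/k)})$ time achievable? In our analysis of the skeletons, the factor $2^{O(\sqrt{\log k})}$ comes from Lemma~\ref{Lem:Short}, where the search for a gap loses a constant factor in each phase. Can our best preprocessing bound be combined with the $O(1)$ query time and $O(n^{1+1/k})$ size of~\cite{C15}? Finally, it would be useful to have a version whose constants are small enough to improve on~\cite{KR} for moderate values of $k$.

\end{document}
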